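# Identifiability of Sparse Stochastic Blockmodels: A Complete Classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stochastic blockmodels are routinely fitted to networks in which a typical node has few neighbors. In this regime, models with different parameters, and even different numbers of communities, can generate practically the same graphs. We determine exactly when this happens. Merge any two blocks that no estimator can tell apart better than chance, and call the result the *core* of the model. We consider all blockmodels with positive connectivities and bounded average degree. Two models with the same core have relative entropy $o(n)$ and can be coupled to differ in $o(n)$ edges. Two models with different cores can be distinguished with exponentially small error, even after a small constant fraction of the edges is corrupted. This answers a question of Bollobás and Riordan for these models, and determines what can be learned robustly from a sparse network, including the number of communities. The proof represents a blockmodel as a configuration model built from its belief propagation messages.

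## 1 Introduction

Most social and biological networks are sparse, and the stochastic blockmodel is the standard description of their communities. To interpret a fitted blockmodel, one has to know which of its features the data determine. Peng and Carvalho (2013) treat two aspects of this question for a Bayesian degree-corrected blockmodel with a fixed number of groups. They find which parameters are redundant when the labels are given, and they remove label switching by passing to a canonical representative.

When the labels are hidden and the average degree is bounded, a third kind of non-identifiability appears. Two weak communities cannot be distinguished from no communities at all (Mossel et al., 2015). In general some communities are visible and others are not, and the two kinds interact. Bollobás and Riordan (2011) asked which sparse inhomogeneous random graph models are *essentially equivalent*, meaning that they can be coupled to differ in $o(n)$ edges. Abbe (2018) lists learning the general sparse blockmodel as an open problem.

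Our contributions are the following.

1. We associate to each blockmodel a canonical reduced model, its core, and prove that the core is a complete invariant for essential equivalence (Section 3). We need no assumption of symmetry, assortativity or signal strength.
2. We show that every blockmodel is close to a configuration model that depends only on the law of its belief propagation messages (Section 4).
3. We deduce what posterior distributions and penalized likelihoods converge to when the parameters and the number of communities are unknown (Section 5).

The hard part is to show that invisible communities can be erased. One cannot simply condition on the visible labels, since revealing them may make the invisible ones detectable. The configuration model avoids this because it does not require the labels to be revealed. Section 6 states the limits of the results, and the proofs are in Section 7.

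## 2 Prior and Related Work

For dense graphs, identifiability is well understood, both for blockmodels (Allman et al., 2011) and for graphons (Borgs et al., 2010). When the degree grows faster than $\log n$, likelihood inference behaves as if the labels were observed (Bickel et al., 2013). At bounded degree, counts of small trees identify generic blockmodels (Bickel et al., 2011). They reveal only the average degree when all blocks have the same expected degree.

Decelle et al. (2011) predicted the phase diagram of that equal-degree case. The threshold for two symmetric communities was established by Mossel et al. (2015, 2018) and Massoulié (2014), and the one for three by OpenAI (2026). With more communities, detection is possible below the Kesten–Stigum bound (Banks et al., 2016). Coja-Oghlan et al. (2018) located the threshold of the symmetric disassortative model. These results compare a blockmodel with an Erdős–Rényi graph, which is the case of a core with one block. Spectral methods estimate eigenvalues above the Kesten–Stigum bound and, under further conditions, the corresponding part of the model (Bordenave et al., 2018; Abbe et al., 2023; Dong and McKenzie, 2026). They do not decide when two structured models are equivalent.

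One step of our proof concerns the limit of the normalized log-likelihood. It has been computed under a convexity condition (Coja-Oghlan et al., 2018) and when belief propagation has a unique fixed point (Yu and Polyanskiy, 2023; Gu and Polyanskiy, 2023). Dominguez and Mourrat (2024) represent it through a fixed point, assuming that it exists. Equality of these limits for two models does not by itself imply that the models are close, so we prove a stronger statement.

We borrow several tools:

- the pinning lemma (Montanari, 2008; Coja-Oghlan et al., 2018) and the cavity scheme of Aizenman et al. (2003);
- the notion of endogeny (Aldous and Bandyopadhyay, 2005);
- configuration models with typed half-edges and their entropy (Bordenave and Caputo, 2015);
- the passage from entropy to coupling (Marton, 1996);
- two ideas from coding theory, namely quantizing a channel by upgrading it (Tal and Vardy, 2013) and monotonicity of the potential along density evolution (Kumar et al., 2014).

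## 3 Sparse Blockmodels and Their Cores

A *model* is a pair $\kappa=(\pi,W)$, where $\pi$ is a positive probability vector on $[K]$ and $W$ is a symmetric $K\times K$ matrix with positive entries. Labels and edges are generated by
$$\sigma_u\overset{\rm iid}{\sim}\pi,\qquad A_{uv}\mid\sigma\overset{\rm ind}{\sim}{\sf Bern}(W_{\sigma_u\sigma_v}/n),\qquad 1\le u<v\le n .$$
We write $P_n^\kappa$ for the law of the graph $G$, and $\kappa\cong\kappa'$ if two models agree up to renaming blocks.

The matrix $W$ may be singular. Degree-corrected models with finitely many values of the node effect are therefore included, a block being a pair (community, node effect). The logistic link $W/(n+W)$ changes $O(1)$ edges in expectation and does not affect our results.

For laws $P,Q$ on multigraphs on $[n]$, let $D(P\|Q)$ be the relative entropy. Let $d(P,Q)$ be the least expected number of edges in which the two graphs differ, over all couplings.

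### 3.1 Canonical Reduction

Let $N_k(U)$ be the number of nodes with label $k$ in a set $U$, and define
$${\sf gap}_{kl}(U)=\frac1n\left|\frac{N_k(U)}{\pi_k}-\frac{N_l(U)}{\pi_l}\right| .$$
An *$s$-estimate* is a subset of the first $\lfloor sn\rfloor$ nodes computed from the subgraph on those nodes. It may use randomization, knowledge of $\kappa$ and unlimited time.

Blocks $k$ and $l$ are *inseparable*, written $k\sim l$, if ${\sf gap}_{kl}(U)\to0$ in probability for every $s<1$ and every sequence of $s$-estimates $U$. This is an equivalence relation. Taking $s<1$ lets the results hold at phase transitions as well.

Given a partition of $[K]$, the corresponding *merging* of $\kappa$ is the model $\bar\kappa=(\bar\pi,\bar W)$ with
$$\bar\pi_a=\sum_{k\in a}\pi_k,\qquad \bar\pi_a\bar\pi_b\bar W_{ab}=\sum_{k\in a,\,l\in b}\pi_k\pi_lW_{kl}.$$
We write $\bar k$ for the class of $k$. The partition is *equitable* if, for every class $b$, the sum $\sum_{l\in b}\pi_lW_{kl}$ depends only on $\bar k$. The **core** $\kappa^\circ$ is the merging along $\sim$, and $K^\circ$ is its number of blocks.

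### 3.2 Parameter Identifiability

Our main result is that the core is exactly what the graph determines (the proof is in Section 7.4).

**Theorem 1.** *Let $\kappa$ and $\kappa'$ be any two models.*

1. *If $\kappa^\circ\cong\kappa'^\circ$, then $d(P_n^\kappa,P_n^{\kappa'})$, $D(P_n^\kappa\|P_n^{\kappa'})$ and $D(P_n^{\kappa'}\|P_n^\kappa)$ are all $o(n)$.*
2. *Otherwise there is $c>0$ such that all three are at least $cn$ for large $n$. Moreover, some test distinguishes the models with error probability at most $e^{-cn}$, even if an adversary adds or deletes $cn$ edges.*

The test does not depend on the names of the nodes, so the same dichotomy holds for edit distance up to graph isomorphism.

The definition of $\sim$ allows a pair to be separated only with small probability, or only for some $n$. The next result, also proved in Section 7.4, rules this out and shows that the partition is rigid.

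**Theorem 2.** *The partition defined by $\sim$ is equitable. Moreover, there are $s<1$, $c>0$ and $s$-estimates $U_1,\dots,U_{K^\circ}$ such that, with probability tending to one, $\max_j{\sf gap}_{kl}(U_j)\ge c$ for all $k\not\sim l$.*

## 4 A Label-Free Representation

For $t\in(0,1]$, let $P_{n,t}^\kappa$ be the law with edge probabilities $tW/n$. The labeled subgraph of $P_n^\kappa$ on $\lfloor tn\rfloor$ nodes follows the model with intensity $t$, up to $o(1)$ in total variation. For a multigraph $G$ with edge set $E$, define
$$Z^\kappa(G)=\sum_{\sigma}\prod_u\pi_{\sigma_u}\prod_{uv\in E}W_{\sigma_u\sigma_v}\exp\Big(-\frac tn\sum_{u<v}W_{\sigma_u\sigma_v}\Big),\qquad F_n^\kappa(t)=\frac1n\mathbb E\log Z^\kappa(G).$$
For simple graphs,
$$\log P_{n,t}^\kappa(G)=|E|\log(t/n)+\log Z^\kappa(G)+O(1+|E|/n).\tag{1}$$

### 4.1 Messages on Trees

The neighborhood of a node converges to a labeled tree $\mathcal T$. Its root label has law $\pi$, and a node of label $k$ has ${\sf Poisson}(tW_{kl}\pi_l)$ children of label $l$. Let $\mathcal T_R$ be this tree cut at depth $R$.

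A *message law* is a distribution $\rho$ on probability vectors $y\in\mathbb R^K$ with mean $\pi$. A node of label $k$ draws its message from $\rho_k(dy)=y_k\rho(dy)/\pi_k$, so that the posterior of the label given $y$ is $y$. If the children of the root carry conditionally independent messages $y^1,\dots,y^r$, the posterior of the root label is
$${\sf bp}(y^1,\dots,y^r)_k=\frac1z\,\pi_ke^{-t(W\pi)_k}\prod_{j=1}^r(Wy^j)_k ,$$
where $z$ is the normalizing constant. Let $T\rho$ be the law of this posterior. With $\Lambda(x)=x\log x-x$, the *Bethe functional* is
$$B(\rho)=\mathbb E\log z-\frac t2\langle\rho,\rho\rangle,\qquad\langle\rho,\rho'\rangle=\iint\Lambda(y^\top Wy')\,\rho(dy)\rho'(dy').$$
Both $T$ and $B$ are weakly continuous.

If $T\rho=\rho$, drawing messages at depth $R$ and propagating them upward gives consistent laws as $R$ varies. This defines a message $m_u$ at every node of $\mathcal T$. Write $m$ for the root message. The fixed point is *endogenous* if $m$ is a function of the labeled tree, that is, if the decreasing sequence
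$$e_R=\mathbb E\big|m-\mathbb E[m\mid\mathcal T_R]\big|^2$$
tends to zero.

### 4.2 Blockmodels as Configuration Models

A function on multigraphs is *Lipschitz* if adding an edge changes it by at most one. Laws $Q_n$ are *concentrated* if, for all such $f$,
$$\log\mathbb E_{Q_n}e^{\theta(f-\mathbb E_{Q_n}f)}\le C\theta^2n,\qquad|\theta|\le1.\tag{2}$$

Each endogenous fixed point yields a reference law for the graph (the proof is in Section 7.2).

**Theorem 3.** *Let $\bar\kappa$ be a merging of $\kappa$ along an equitable partition, possibly $\kappa$ itself. Let $\rho$ be an endogenous fixed point for $(\bar\kappa,t)$, and let $\varepsilon>0$. There are configuration models $Q_n$, depending only on $(\bar\kappa,t,\rho,\varepsilon)$, and random colorings $\chi$ of the nodes by the blocks of $\bar\kappa$, with the following properties.*

1. *The $Q_n$ are concentrated, with a constant depending only on $\max\bar W$.*
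2. *For large $n$,*
$$D(P^\kappa_{n,t}\|Q_n)+I(\chi;\sigma\mid G)\le n\big(F_n^\kappa(t)-B(\rho)+\varepsilon\big).\tag{3}$$
3. *The fraction of nodes with label $k$ and color $j$ converges in probability to $S_{\bar kj}\,\pi_k/\bar\pi_{\bar k}$. Here $S$ is symmetric and $S-\int yy^\top d\rho+\varepsilon I$ is positive semidefinite.*

The right side of (3) can be made an arbitrarily small multiple of $n$ (the proof is in Section 7.3).

**Theorem 4.** *For every model, $F_n^\kappa$ converges to a continuous function $F^\kappa$ on $(0,1]$. For a dense set of $t$ there is an endogenous fixed point with $B(\rho)=F^\kappa(t)$.*

At these $t$, the two theorems show that $F^\kappa(t)$ is the maximum of $B$ over endogenous fixed points. This also describes the core without reference to estimators. Section 7.4 shows that, for such $t<1$ close enough to $1$ and any maximizer $\rho$,
$$k\sim l\iff y_k/\pi_k=y_l/\pi_l\quad\text{for $\rho$-almost every }y.\tag{4}$$

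## 5 Posterior Inference

Let $\Theta$ be a compact set of models with a bounded number of blocks. Suppose that $G\sim P_n^\kappa$ and $\kappa^\circ\in\Theta$; the true model need not lie in $\Theta$. Put $\mathcal E=\{\kappa'\in\Theta:\kappa'^\circ\cong\kappa^\circ\}$. The next result is proved in Section 7.5.

**Theorem 5.** *The following statements hold, even after $o(n)$ edges are changed arbitrarily.*

1. *For any prior on $\Theta$ with $\kappa^\circ$ in its support, the posterior probability of every neighborhood of $\mathcal E$ tends to one in probability.*
2. *For every sufficiently small $\varepsilon>0$, any maximizer over $\Theta$ of $\log P_n^{\kappa'}(G)-\varepsilon nK(\kappa')$ has $K^\circ$ blocks with probability tending to one, and converges in probability to $\kappa^\circ$ up to renaming.*

Conversely, by Theorem 1(1), any quantity that can be estimated consistently under $o(n)$ edge changes is a function of the core. In this sense $K^\circ$ is the number of communities of a sparse network.

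### 5.1 Illustrative Examples

*Planted partition.* Take $\pi$ uniform, $W_{kk}=a$ and $W_{kl}=b$ for $k\ne l$. The relation $\sim$ is invariant under all permutations, so $K^\circ$ is $1$ or $K$. For every $K$, either the model is equivalent to an Erdős–Rényi graph, or all pairs of communities can be separated and $(K,a,b)$ is identifiable.

*Two binary traits.* Take uniform labels $x\in\{\pm1\}^2$ and
$$W_{xx'}=w\,(1+\lambda_1x_1x_1'+\lambda_2x_2x_2'+\lambda_3x_1x_2x_1'x_2').$$
By symmetry the classes of $\sim$ are the cosets of a subgroup. If each trait is correlated with some $s$-estimate, $s<1$, this subgroup is trivial. Then $\lambda_3$ is identifiable, however far it lies below the Kesten–Stigum bound. If the classes are the level sets of $x_1$, the model is equivalent to the one with $\lambda_2=\lambda_3=0$.

## 6 Discussion

We have shown that a sparse blockmodel is determined, up to $o(n)$ edges, by the blocks that can be told apart and the average connectivities between them. Robust learning of parameters and recovery of labels therefore have the same thresholds in every model we consider.

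Theorem 1(1) does not assert contiguity, and contiguity can fail. At the Kesten–Stigum point of the symmetric two-community model the core has one block, yet cycle counts distinguish the model from an Erdős–Rényi graph. By Theorem 1, no such test survives $o(n)$ edge changes. We do not know whether models with the same core are contiguous away from their thresholds.

The proofs use finitely many blocks and positive connectivities, so general graphons and hard constraints remain open. The procedures in Theorems 2 and 5 are not claimed to run in polynomial time.

## 7 Appendix

Constants $C,c>0$ do not depend on $n$ and may change from line to line.

### 7.1 Two Preliminary Lemmas

**Lemma 1.**

1. *The laws $P_{n,t}^\kappa$ are concentrated, and $F_n^\kappa$ is Lipschitz in $t$, uniformly in $n$.*
2. *If $Q$ satisfies (2) and $D(P\|Q)\le\varepsilon n$ with $\varepsilon\le1$, then $d(P,Q)\le C\sqrt\varepsilon\,n$.*
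3. *For $P=P_n^\kappa$, $P'=P_n^{\kappa'}$ and $f=\log(Z^\kappa/Z^{\kappa'})$, we have $D(P\|P')=\mathbb E_Pf+O(1)\le C\,d(P,P')+O(1)$.*

*Proof.* Let $g$ be Lipschitz. Given $\sigma$, its edge-exposure martingale has increments bounded by $1$ with conditional variances at most $C/n$. Changing one label changes $\mathbb E[g\mid\sigma]$ by at most $C$. The Bernstein and Azuma bounds give (2).

Adding an edge multiplies $Z^\kappa$ by a factor between $\min W$ and $\max W$, so $\log Z^\kappa$ is a constant multiple of a Lipschitz function. Coupling two intensities now gives the claim about $F_n^\kappa$.

For part 2, the entropy inequality gives $\mathbb E_Pg-\mathbb E_Qg\le(\varepsilon n+C\theta^2n)/\theta$. Take $\theta=\sqrt\varepsilon$ and use Kantorovich duality. For part 3, equation (1) gives the identity, and also $\mathbb E_{P'}f\le O(1)$. Finally, $\mathbb E_Pf-\mathbb E_{P'}f\le C\,d(P,P')$. ∎

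Write $\rho\preceq\rho'$ if there is a coupling with $\mathbb E[y'\mid y]=y$. In that case put
$$\|\rho'-\rho\|=\mathbb E|y'-y|^2=\int|y|^2\,d(\rho'-\rho).$$
A $\rho$-message can then be simulated from a $\rho'$-message, so $T\rho\preceq T\rho'$.

**Lemma 2.** *If $\rho\preceq\rho'$ and $T\rho\preceq\rho'$, then $B(\rho')\ge B(\rho)-C\|\rho'-\rho\|\,\|\rho'-T\rho\|$.*

*Proof.* The second derivative of $\Lambda(y^\top Wx)$ in $y$, in direction $w$, is $(w^\top Wx)^2/(y^\top Wx)$. This is convex in $x$, with Hessian at most $C|w|^2$. Taylor's formula in both variables therefore gives, for $\rho\preceq\rho'$ and $\eta\preceq\eta'$,
$$0\le\langle\rho'-\rho,\eta'-\eta\rangle\le C\|\rho'-\rho\|\,\|\eta'-\eta\|.\tag{5}$$

Let $\Delta=\rho'-\rho$ and $\rho^s=\rho+s\Delta$, so that $\rho\preceq\rho^s\preceq\rho'$. Given root label $k$, the incoming messages form a Poisson process of intensity $t(Wy)_k\rho^s(dy)$. Adding a point $y$ multiplies $z$ by ${\sf bp}^\top Wy$. Differentiating in the intensity, and using $\int y\,d\Delta=0$, we obtain
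$$\frac1t\frac{d}{ds}B(\rho^s)=\langle\Delta,T\rho^s-\rho^s\rangle=\langle\Delta,T\rho^s-T\rho\rangle+\langle\Delta,\rho'-\rho^s\rangle-\langle\Delta,\rho'-T\rho\rangle .$$
Apply (5) to the three terms and integrate. ∎

### 7.2 Proof of Theorem 3

In this subsection $\pi$, $W$, $K$ and $\mathcal T$ refer to $\bar\kappa$, and $\tau_u$ is the class of $\sigma_u$. By equitability, the local limit of $(G,\tau)$ is $\mathcal T$. In this limit the label $\sigma$ of the root is conditionally independent of $\mathcal T$ given its class.

**Step 1: hints on the tree.** Fix an integer $M$. Give each node $u$ a *hint* $Y_u$, the vector of counts of $M$ labels. One of these labels is $\tau_u$, and the other $M-1$ are independent draws from $m_u$. We omit subscripts at the root.

Given $m$, the label $\tau$ has law $m$, so all $M$ labels are i.i.d. Hence
$$\mathbb P(\tau=k\mid Y,m)=\frac{Y(k)}M,\qquad I(Y;\tau\mid m)\le\mathbb E\sum_k\frac{(Y(k)/M-m(k))^2}{m(k)}\le\frac KM.\tag{6}$$

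Let $\mathcal G_R$ be generated by the unlabeled tree and its hints up to depth $R$. Let $\mathcal G_R'$ be the same without the root hint. We claim that **$m$ is $\mathcal G'_\infty$-measurable**.

At each node $u$ of depth $R\ge1$, draw $\tilde m_u$ independently from the conditional law of $m$ given $Y=Y_u$. By (6), $\tau$ and $m$ are conditionally independent given $Y$. So, given $\mathcal T_R$, the $\tilde m_u$ are independent with laws $\rho_{\tau_u}$, exactly like the $m_u$.

Propagating them gives a root message $\tilde m$ that has the same joint law with $\mathcal T_R$ as $m$. Thus $\mathbb E|m-\tilde m|^2\le4e_R\to0$. Since $\tilde m$ uses only $\mathcal G_R'$ and independent randomness, the claim follows.

Endogeny gives $H(Y\mid\mathcal T)=H(Y\mid m,\tau)$. With the claim and (6), this yields
$$\lim_{R\to\infty}H(Y\mid\mathcal G_R')-H(Y\mid\mathcal T)\le I(Y;\tau\mid m)\le K/M.\tag{7}$$

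Let $\eta_R$ be the law of the posterior of $\tau$ given $\mathcal G_R$. Let $\eta_R^+$ be the law of the posterior when all messages up to depth $R$ are revealed as well. By the claim, applied at every node, both sequences converge to the same law $\eta_\infty$, and $\eta_\infty\succeq\rho$.

We have $\eta_R^+\preceq\eta^+_{R+1}$. Removing the root hint from the data that define $\eta_{R+1}^+$ gives the posterior law $T\eta_R^+$. These reduced data determine $m$, so the root hint adds information at most $I(Y;\tau\mid m)$. By Pinsker's inequality,
$$T\eta_R^+\preceq\eta_{R+1}^+,\qquad\|\eta^+_{R+1}-T\eta_R^+\|\le2K/M .$$
Apply Lemma 2 and sum over $R$, using $\sum_R\|\eta^+_{R+1}-\eta_R^+\|\le1$:
$$B(\eta_\infty)\ge B(\eta_0^+)-C/M.\tag{8}$$
Here $\eta_0^+$ is the law of $Y/M$, which tends to $\rho$ as $M\to\infty$.

**Step 2: finitely many types.** Take $M$ large and then $R$ large. Next, for a large $L$, replace $m_u$ in the definition of $Y_u$ by its conditional expectation given the first $L$ generations of the labeled subtree of $u$. With probability $1/L$, replace the hint by a uniformly random one. As $L\to\infty$, endogeny implies that the joint law of labels and hints up to depth $R+1$ converges in total variation, and that $H(Y\mid\mathcal T)$ converges.

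Finally fix a large cap, and define
$$A_u^0=Y_u,\qquad A_u^{r+1}=\big(Y_u,\ \text{multiset of the $A^r$ of the children of $u$, with multiplicities capped}\big).$$
Call $A_u=A_u^R$ the *type* of $u$. There are finitely many types, each of positive probability. By induction, $A_u^{r+1}$ determines $A_u^r$. So the type of a node is a function of its hint and of the multiset ${\sf In}$ of its children's types.

Let $\alpha_a=\mathbb P(A=a)$, let $y_a$ be the posterior of $\tau$ given $A=a$, and let $\eta$ be the law of $y_A$. The probability that the cap is reached tends to zero as the cap grows. By (7), (8) and $T\eta_\infty\succeq\rho$, we can therefore choose the parameters so that
$$H(Y\mid{\sf In})-H(Y\mid\mathcal T)\le\varepsilon,\qquad B(\eta)\ge B(\rho)-\varepsilon,\tag{9}$$
and so that $S=\int yy^\top\,d(T\eta)$ satisfies the matrix inequality in part 3.

Let $p$ and $q$ be the conditional laws of $Y$ given $\mathcal T_L$ and given ${\sf In}$. Both are bounded below.

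**Step 3: the configuration model.** Each node independently draws a *star* as follows.

- Draw $k\sim\pi$.
- For each type $a$, create ${\sf Poisson}(t\alpha_a(Wy_a)_k)$ half-edges with incoming type $a$.
- Give each half-edge an independent hint drawn from $q$, conditioned on the incoming types of the other half-edges.

The hint and those other types determine an outgoing type $b$, and we say that the half-edge has *kind* $(a,b)$. Match kinds $(a,b)$ and $(b,a)$ by a uniform maximum matching, and discard unmatched half-edges. This defines a law $Q_n$ on multigraphs with hints. We use the same symbol for the law of the multigraph.

To check (2), let $f$ be Lipschitz. Given the stars, exposing the matching gives a martingale with increments at most $4$ and at most one step per half-edge. Inserting one half-edge changes a uniform maximum matching by at most two edges under a suitable coupling. Replacing a star therefore changes $\mathbb E[f\mid\text{stars}]$ by at most twice the sum of the old and new degrees. The degrees are independent and dominated by ${\sf Poisson}(\max W)$. The two martingale bounds and the Cauchy–Schwarz inequality give (2), with $C$ depending only on $\max W$.

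**Step 4: relative entropy.** Let $G\sim P^\kappa_{n,t}$. For each directed edge $u\to v$, consider the $\tau$-labeled tree of non-backtracking walks from $u$ whose first step avoids $v$. Draw a hint $Y_{u\to v}$ from $p$ applied to this tree, independently over directed edges. The recursion of Step 2 then gives each directed edge a type, and each node a star. These are functions of $(G,Y)$.

Under $Q_n$, a star $\{(a_j,Y_j)\}_j$ has probability equal to
$$\sum_k\pi_ke^{-t(W\pi)_k}\prod_j t\,\alpha_{a_j}(Wy_{a_j})_k\,q(Y_j\mid\{a_i\}_{i\ne j})\tag{10}$$
divided by the product of the factorials of its multiplicities. These factorials also count the matchings that produce $(G,Y)$. Hence $Q_n(G,Y)$ is at least the product of (10) over the nodes, divided by the total number of matchings.

If $n_{ab}$ half-edges have kind $(a,b)$, then by Stirling's formula the logarithm of the number of matchings is
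$$\frac12\sum_{a,b}n_{ab}(\log n_{ab}-1)+O(\log n).$$
In the local limit, the two sides of an edge are independent given the labels of its endpoints. Therefore $n_{ab}/n\to t\alpha_a\alpha_b\,y_a^\top Wy_b$ in probability. All normalized terms are uniformly integrable, since the alphabets are finite and the degrees have Poisson tails.

The terms in $\log\alpha_a$ cancel between the stars and the matchings, leaving
$$\mathbb E[-\log Q_n(G,Y)]\le\mathbb E|E|\log\frac nt-nB(\eta)-\mathbb E\sum_{u\to v}\log q(Y_{u\to v}\mid\cdot)+o(n).$$
On the other hand, by (1) and the chain rule,
$$H(G,Y)=\mathbb E|E|\log\frac nt-nF_n^\kappa(t)+I(Y;\sigma\mid G)-\mathbb E\sum_{u\to v}\log p(Y_{u\to v}\mid\cdot)+O(1).$$
A node of class $k$ has on average $t(W\pi)_k$ outgoing edges in the limit. So, by (9),
$$\frac1n\mathbb E\sum_{u\to v}\log\frac pq\to\mathbb E\big[t(W\pi)_\tau D(p\|q)\big]\le C\big(H(Y\mid{\sf In})-H(Y\mid\mathcal T)\big)\le C\varepsilon .$$
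Subtracting the entropy from the cross-entropy gives
$$D\big({\rm Law}(G,Y)\,\|\,Q_n\big)+I(Y;\sigma\mid G)\le n\big(F_n^\kappa(t)-B(\rho)+C\varepsilon\big)+o(n).$$

Draw the color $\chi_v$ from ${\sf bp}$ applied to the vectors $y_a$ of the types entering $v$. In the local limit this vector is a posterior of $\tau_v$ with law $T\eta$, which gives part 3. Data processing and a rescaling of $\varepsilon$ give (3). ∎

### 7.3 Proof of Theorem 4

We also use the Poisson version of the model, in which each pair carries ${\sf Poisson}(tW_{\sigma_u\sigma_v}/n)$ edges. It can be coupled with the original to differ in $O(1)$ edges on average, so it changes $F_n^\kappa$ by $O(1/n)$.

The next lemma holds for both versions. Let $t$ be fixed or random in a compact subinterval of $(0,1]$. Let $J$ be uniform on $\{0,\dots,J_n-1\}$, where $J_n\to\infty$ and $J_n=o(n)$. Let $\mu$ be the posterior given $G$, $t$, $J$ and the first $J$ labels. Write $m_u$ for its marginals, and put $\hat\rho=n^{-1}\sum_u\delta_{m_u}$.

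The *$R$th shell* is the set of edges that leave the ball of radius $R$ around node $n$. Let $\tilde m_n$ be the marginal of node $n$ after this shell is resampled, given the ball, all labels and all other edges.

**Lemma 3.** *Suppose that $(t,\hat\rho)$ converges in law to $(t,\rho)$ along a sequence of $n$.*

1. *For weights $|w_u|\le1$ that are functions of the data, $n^{-1}\sum_uw_u\big(1\{\sigma_u=k\}-m_u(k)\big)\to0$ in probability.*
2. *Almost surely, $\rho$ is a fixed point at intensity $t$.*
3. *For each $R$, $\mathbb E|m_n-\tilde m_n|^2\to2\,\mathbb E\,e_R(t,\rho)$.*

*Proof.* Let $h_j$ be the entropy of $\sigma_{j+1}$ given $G$, $t$ and the first $j$ labels. It decreases in $j$ by exchangeability. The expected relative entropy between the joint posterior of $r$ unrevealed nodes and the product of their marginals is
$$\mathbb E\sum_{i<r}(h_J-h_{J+i})\le r^2\log K/J_n .$$
So the posterior of $r$ uniformly chosen nodes is asymptotically a product. The same holds after a fixed number of nodes is deleted. The case $r=2$ gives part 1 by a second moment bound. Taking $w_u=1$ shows that $\rho$ has mean $\pi$.

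Let $\mathcal B$ be the ball of radius $R$. With probability tending to one it contains no revealed node, and its labeled law converges to that of $\mathcal T_R$. Condition on it. Let $\mu'$ and $\hat\rho'$ be computed from the graph outside $\mathcal B$.

This conditioning reweights the outside labels by a bounded function of their empirical frequencies, which is asymptotically constant. The product property therefore holds for $\mu'$. The shell edges are independent given the labels. By part 1 for $\mu'$, the $\mu'$-marginals of the outer neighbors of a depth-$R$ node of label $k$ form, asymptotically, a Poisson process of intensity $t(Wy)_k\hat\rho'(dy)$.

By Bayes' rule, $\mu$ is proportional to $\mu'\otimes\pi^{\otimes\mathcal B}$ times a factor $W_{\sigma_u\sigma_v}$ for each edge meeting $\mathcal B$, times a non-edge factor. The last factor is bounded above and below, and equals $\prod_{u\in\mathcal B}e^{-t(W\pi)_{\sigma_u}}+o(1)$ outside a set of vanishing $\mu'$-measure.

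Given their number, the outer neighbors have bounded density with respect to uniformly chosen nodes. So the product property applies to them jointly with one further uniform node. This has two consequences. First, $m_n$ is obtained by iterating ${\sf bp}$ from the outer marginals, up to an error tending to zero in probability. Second, the further node has asymptotically the same marginal under $\mu$ and $\mu'$, so $\hat\rho-\hat\rho'\to0$.

For $R=0$, the limit of $m_n$ thus has conditional law $T\rho$ given $(t,\rho)$. By exchangeability it also has conditional law $\rho$, which proves part 2. For general $R$, the pair $(m_n,\tilde m_n)$ converges to the root messages of one labeled tree $\mathcal T_R$ with two conditionally independent sets of boundary messages. This proves part 3. ∎

Now work with the Poisson version, and let $t$ be uniform on a compact interval $\mathcal I\subset(0,1]$. Put $F^*=\limsup_n\mathbb E\,F_n^\kappa(t)$.

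**Step 1: a fixed point with a large Bethe value.** Let $\Phi_n(t)$ be the expected logarithm of the sum $Z^\kappa$ restricted to labelings that agree with the revealed labels. It differs from $nF_n^\kappa(t)$ by at most $J_n\log K$.

If $J_n$ is held constant, then $\limsup_n\mathbb E[\Phi_{n+1}(t)-\Phi_n(t)]\ge F^*$. By a diagonal choice, there is a sequence of $n$, with $J_n\to\infty$ and $J_n=o(n)$, along which
$$\mathbb E[\Phi_{n+1}(t)-\Phi_n(t)]\ge F^*-o(1).$$
Here both terms use the same $J_n$. Pass to a subsequence along which $(t,\hat\rho)$ converges in law.

Let $t'=tn/(n+1)$. Deleting the last node from the model $(n+1,t)$ gives the model $(n,t')$. The calculation in Lemma 3 with $R=0$ shows that the ratio of the two partition functions converges in law to $z$. Its logarithm is bounded by $C(1+\text{degree})$, so
$$\mathbb E[\Phi_{n+1}(t)-\Phi_n(t')]\to\mathbb E\log z .$$
Differentiating in the edge intensity gives
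$$\Phi_n'(t)=\frac1n\sum_{u<v}\mathbb E\,\Lambda\big(\mu(W_{\sigma_u\sigma_v})\big).$$
The product property then gives $\mathbb E[\Phi_n(t)-\Phi_n(t')]\to\mathbb E[\tfrac t2\langle\rho,\rho\rangle]$. In both limits we use that multiplying $t$ by $1+O(1/n)$ changes its law by $o(1)$ in total variation. Hence
$$F^*\le\mathbb E\,B(\rho).\tag{11}$$

**Step 2: this fixed point is endogenous.** Keep each edge of $G$ independently with probability $1-\delta$. Let $g$ be the posterior marginal of node $n$ given the thinned graph and the revealed labels. Let $f(G)$ be the average of $g$ over the thinning.

Put $v(t)=\mathbb E[|m_n|^2\mid t]\in[0,1]$. Since $g$ is a conditional expectation of $m_n$,
$$\mathbb E|m_n-f(G)|^2\le\mathbb E|m_n-g|^2=\mathbb E\big[v(t)-v((1-\delta)t)\big]\le C\delta .$$

For a fixed graph, $f(G)-f(G-e)$ equals $\sqrt{(1-\delta)/\delta}$ times the coefficient of $g$ on the standardized indicator that $e$ is kept. These indicators are orthonormal, so Bessel's inequality gives
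$$\sum_{e\in E}|f(G)-f(G-e)|^2\le1/\delta.\tag{12}$$

Given the ball, the labels and all other edges, the $R$th shell is a Poisson process. By the Poincaré inequality and the Mecke formula (Last and Penrose, 2017), the expected conditional variance of $f$ is at most
$$\mathbb E\sum_{e\in R\text{th shell}}|f(G)-f(G-e)|^2 .$$
Different shells are disjoint. Averaging over $R<R_0$, and using (12) and Lemma 3(3), we get
$$\mathbb E\,e_{R_0}\le\frac1{R_0}\sum_{R<R_0}\mathbb E\,e_R\le C\Big(\delta+\frac1{\delta R_0}\Big).$$
Let $R_0\to\infty$ and then $\delta\to0$. Thus $\rho$ is almost surely endogenous.

**Step 3: conclusion.** Let $F^\kappa=\liminf_nF_n^\kappa$. Theorem 3 with $\bar\kappa=\kappa$ gives $B(\rho)\le F^\kappa(t)$, because the left side of (3) is nonnegative. With (11) and Fatou's lemma,
$$F^*\le\mathbb E\,B(\rho)\le\mathbb E\,F^\kappa(t)\le F^* .$$
Therefore $B(\rho)=F^\kappa(t)$ almost surely, and $F_n^\kappa\to F^\kappa$ in $L^1(\mathcal I)$. By Lemma 1(1) the convergence is uniform on $\mathcal I$. The interval $\mathcal I$ was arbitrary. ∎

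### 7.4 Proofs of Theorems 1 and 2

**Lemma 4.** *Let $\rho$ be a fixed point for $(\kappa,t)$. Put $k$ and $l$ in the same class if $y_k/\pi_k=y_l/\pi_l$ on the support of $\rho$.*

1. *This holds if and only if $(Wy)_k=(Wy)_l$ on the support. The partition is equitable, and the merged matrix $\bar W$ has distinct rows.*
2. *Summing $y$ over classes maps $\rho$ to a fixed point $\bar\rho$ for $\bar\kappa$ with $B(\bar\rho)=B(\rho)$ and $\int yy^\top d\bar\rho$ positive definite. If $\rho$ is endogenous, so is $\bar\rho$.*

*Proof.* Let $\mathcal A\subset\mathbb R^K$ be the algebra, under coordinatewise multiplication, generated by the constants and the vectors $Wy$ with $y$ in the support. It consists of all vectors that are constant on the classes of some partition. It contains $W\pi=\int Wy\,d\rho$, and hence the invertible element $e^{-tW\pi}$.

Since $T\rho=\rho$, the support is the closure of the set of all ${\sf bp}(y^1,\dots,y^r)$ with $r\ge0$ and each $y^j$ in the support. The vectors $y/\pi$ therefore span $e^{-tW\pi}\mathcal A=\mathcal A$. So the two descriptions of the partition agree.

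If $f\in\mathcal A$, then $\pi f$ is a linear combination of points of the support, so $W(\pi f)\in\mathcal A$. This is equitability.

On the support, $(Wy)_k=(\bar W\bar y)_{\bar k}$, where $\bar y$ is the vector of class sums. Thus the rows of $\bar W$ are distinct, and both ${\sf bp}$ and $B$ commute with the projection. The vectors $\bar y$ span, because the vectors $y/\pi$ span $\mathcal A$. Finally, $\rho_k$ depends only on $\bar k$. Hence $\mathbb E[m\mid\mathcal T_R]$ depends on the labels only through their classes, and endogeny passes to $\bar\rho$. ∎

We next describe a test based on held-out nodes. Split the nodes, or an initial segment of them, into consecutive sets $V_0$ and $V_1$ of sizes proportional to $n$. The *profile* of a coloring $\chi:V_0\to[q]$ is the matrix
$$\lambda_{kj}=\frac1n\sum_{u\in V_0,\ \chi_u=j}W_{k\sigma_u},$$
whose entries lie in $[0,\max W]$.

For $v\in V_1$, let $X_v\in\mathbb N^q$ count the neighbors of $v$ in $V_0$ by color. The coloring has the observable statistic
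$$\hat\Gamma=\Big(\frac1{|V_1|}\sum_{v\in V_1}\delta_{X_v},\ \ \frac n{|V_1|^2}\sum_{u,v\in V_1}A_{uv}\,\delta_{(X_u,X_v)}\Big).$$
Let ${\sf Poi}(\lambda_k)$ be the product Poisson law whose means form row $k$ of $\lambda$, and put
$$\Gamma(\kappa,\lambda)=\Big(\sum_k\pi_k{\sf Poi}(\lambda_k),\ \ \sum_{k,l}\pi_k\pi_lW_{kl}\,{\sf Poi}(\lambda_k)\otimes{\sf Poi}(\lambda_l)\Big).$$
Fix a metric for pointwise convergence of such pairs.

A *list* is a collection of $e^{o(n)}$ colorings computed from $G[V_0]$ and independent randomness. Given the labels, $G[V_0]$ and the list, the edges meeting $V_1$ are independent. Chernoff bounds, the Poisson approximation of binomials and a union bound therefore give, in any model and for each $\gamma>0$,
$$\mathbb P\big(\text{some coloring in the list has }{\rm dist}(\hat\Gamma,\Gamma(\kappa,\lambda))>\gamma\big)\le e^{-cn}.\tag{13}$$

**Lemma 5.** *Let $\mathcal L$ be a compact set of profiles. Suppose that along some sequence of $n$:*

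- *under $\kappa$, with probability bounded away from zero, a list contains a coloring whose profile is within $o(1)$ of $\mathcal L$;*
- *$D(P_n^\kappa\|P_n^{\kappa'})=o(n)$.*

*Then, for some $\lambda\in\mathcal L$, merging the blocks of $\kappa$ that have equal rows in $\lambda$ gives a model that is also a merging of $\kappa'$.*

*Proof.* Suppose that the compact set $\Gamma(\kappa,\mathcal L)$ is disjoint from the compact set of all $\Gamma(\kappa',\lambda')$, and let $3\gamma$ be their distance. Run the same list procedure under both models. Consider the event that some coloring has $\hat\Gamma$ within $\gamma$ of $\Gamma(\kappa,\mathcal L)$. By (13), its probability is bounded below under $\kappa$ and is at most $e^{-cn}$ under $\kappa'$. This forces $D(P_n^\kappa\|P_n^{\kappa'})\ge c'n$, a contradiction.

Hence $\Gamma(\kappa,\lambda)=\Gamma(\kappa',\lambda')$ for some $\lambda\in\mathcal L$ and some $\lambda'$. Distinct product Poisson laws are linearly independent, so $\Gamma$ determines the measures
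$$\sum_k\pi_k\delta_{\lambda_k}\qquad\text{and}\qquad\sum_{k,l}\pi_k\pi_lW_{kl}\,\delta_{(\lambda_k,\lambda_l)} .$$
The two mergings therefore coincide. ∎

**Step 1: an equivalent merged model.** By Theorem 4 there are $t_i\uparrow1$, with $t_i<1$, and endogenous fixed points $\rho_i$ with $B(\rho_i)=F^\kappa(t_i)$. After passing to a subsequence, they all define the same partition $\mathcal P$ in Lemma 4. Let $\bar\kappa$ be the merging along $\mathcal P$, with $\bar K$ blocks.

Apply Theorem 3 to the fixed points that Theorem 4 provides for $\bar\kappa$. This gives $F^{\bar\kappa}\le F^\kappa$ on a dense set, and so everywhere. In particular,
$$F^{\bar\kappa}(t_i)\le F^\kappa(t_i)=B(\bar\rho_i).$$

Now apply Theorem 3 with $\bar\rho_i$ twice, once to $\kappa$ and once to $\bar\kappa$. Both $P_{n,t_i}^\kappa$ and $P_{n,t_i}^{\bar\kappa}$ have relative entropy at most $2\varepsilon n$ with respect to **the same** $Q_n$. By Lemma 1(2), their distance is at most $C\sqrt\varepsilon\,n$. As $\varepsilon$ is arbitrary, it is $o(n)$. Raising $t_i$ to $1$ adds at most $C(1-t_i)n$ edges on average. Therefore, using Lemma 1(3),
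$$d(P_n^\kappa,P_n^{\bar\kappa})=o(n),\qquad D(P_n^\kappa\|P_n^{\bar\kappa})=o(n).\tag{14}$$

**Step 2: a list that separates the classes of $\mathcal P$.** Let $t=t_1$ and $V_0=[\lfloor tn\rfloor]$. Theorem 3 gives a coloring $\chi$ of $V_0$ with $I(\chi;\sigma\mid G[V_0])\le2\varepsilon n$. Row $k$ of its profile converges to $t(\bar WS)_{\bar k}$.

By Lemma 4, the rows of $\bar W$ are distinct, and the least eigenvalue of $S$ is bounded below uniformly in small $\varepsilon$. So there is $c_0>0$, independent of $\varepsilon$, such that the limit lies in the compact set
$$\mathcal L_0=\{\lambda:\ \text{rows are equal within classes and at $\ell^1$-distance at least $c_0$ across classes}\}.$$

Call a coloring *good* if its profile is within $\varepsilon$ of $\mathcal L_0$. The variable
$$\log\frac{\mathbb P(\chi\mid\sigma,G[V_0])}{\mathbb P(\chi\mid G[V_0])}$$
has mean at most $2\varepsilon n$, and its negative part has mean at most $1$. So, with probability at least $1-C\sqrt\varepsilon$, it is at most $\sqrt\varepsilon\,n$ and $\chi$ is good.

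It follows that, with probability at least $1-2C\sqrt\varepsilon$ over the labels and the graph, an independent draw from $\mathbb P(\chi\in\cdot\mid G[V_0])$ is good with probability at least $\frac12e^{-\sqrt\varepsilon n}$. Take $e^{2\sqrt\varepsilon n}$ such draws, and let $\varepsilon\to0$ slowly with $n$. We obtain a list that, with probability tending to one, contains a coloring whose profile is within $o(1)$ of $\mathcal L_0$.

**Step 3: blocks in one class are inseparable.** Let $k$ and $l$ lie in one class of $\mathcal P$. Suppose that, along a subsequence, some $s$-estimate $U$ with $s<1$ has ${\sf gap}_{kl}(U)\ge c$ with probability at least $c$. We may take $s\ge t$.

Apply Lemma 3 to the subgraph on the first $\lfloor sn\rfloor$ nodes, along a further subsequence. By its first part,
$${\sf gap}_{kl}(U)\le\int\big|y_k/\pi_k-y_l/\pi_l\big|\,d\hat\rho+o_P(1).$$
So with positive probability the limiting fixed point puts $k$ and $l$ in different classes. By Lemma 4, the quantity $n^{-1}\sum_u|(Wm_u)_k-(Wm_u)_l|$ is then bounded below with probability bounded below.

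Color each node $u$ by the sign of $(Wm_u)_k-(Wm_u)_l$. By Lemma 3(1), the $\ell^1$-distance between rows $k$ and $l$ of the profile equals this quantity up to $o_P(1)$. Trying all $K^J=e^{o(n)}$ values of the revealed labels gives a list that contains this coloring.

Extend the colorings of Step 2 to the first $\lfloor sn\rfloor$ nodes with one extra color, and form all products of a coloring from each list. Refining a coloring does not decrease $\ell^1$-distances between rows. So, with probability bounded below, some profile has $\bar K+1$ rows at pairwise distance at least a positive constant: rows $k$ and $l$, and one row from each other class.

By Lemma 5 and (14), a model with more than $\bar K$ blocks is then a merging of $\bar\kappa$. This is impossible, so $k\sim l$.

**Step 4: blocks in different classes are separated.** Fix $s\in(t,1)$ and let $V_1=[\lfloor sn\rfloor]\setminus V_0$. From the list of Step 2, select the coloring whose $\hat\Gamma$ is closest to $\Gamma(\kappa,\mathcal L_0)$, and let $\lambda$ be its profile. By (13), $\Gamma(\kappa,\lambda)$ is within $o_P(1)$ of $\Gamma(\kappa,\mathcal L_0)$.

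The color classes are $s$-estimates. By Step 3 and equitability, the rows of $\lambda$ agree within each class of $\mathcal P$ up to $o_P(1)$. By compactness and the uniqueness of Poisson mixtures, rows from different classes must then be at distance at least $c_0-o_P(1)$.

Put $U_j=\{v\in V_1:X_v(j)=0\}$ for $j\le\bar K$. The union bound that gave (13) also gives
$$\frac{N_k(U_j)}{n\pi_k}=(s-t)e^{-\lambda_{kj}}+o_P(1).$$
So these sets separate every pair of blocks in different classes, with probability tending to one.

Steps 3 and 4 show that $\mathcal P$ is the partition defined by $\sim$, so $\bar\kappa=\kappa^\circ$. This proves Theorem 2. The argument applies to any partition that arises along some sequence $t_i\uparrow1$, and there are finitely many partitions. This proves (4).

**Step 5: classification.** Theorem 1(1) follows from (14), the triangle inequality and Lemma 1(3).

Conversely, suppose that $d(P_n^\kappa,P_n^{\kappa'})=o(n)$ along a subsequence. By (14) for $\kappa'$ and Lemma 1(3), we have $D(P_n^\kappa\|P_n^{\kappa'^\circ})=o(n)$ along it. Lemma 5 with $\mathcal L_0$ shows that $\kappa^\circ$ is a merging of $\kappa'^\circ$. By symmetry, $\kappa'^\circ$ is a merging of $\kappa^\circ$. The cores thus have equally many blocks, and are isomorphic.

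If the cores are not isomorphic, we therefore have $d(P_n^\kappa,P_n^{\kappa'})\ge cn$ for all large $n$. By Lemma 1(2), both relative entropies are at least $c'n$. The statistic $f=\log(Z^\kappa/Z^{\kappa'})$ has mean at least $c'n-O(1)$ under $\kappa$ and at most $O(1)$ under $\kappa'$. It is a constant multiple of a Lipschitz function. By (2), comparing it with $c'n/2$ gives a test with exponentially small error that tolerates $c''n$ edge changes. ∎

### 7.5 Proof of Theorem 5

On the event $|E|\le Cn$, the functions $\kappa'\mapsto n^{-1}\log Z^{\kappa'}(G)$ are uniformly Lipschitz on $\Theta$, and so are their expectations. Put $D_n(\kappa')=n^{-1}D(P_n^\kappa\|P_n^{\kappa'})$. By (1) and (2),
$$\frac1n\log\frac{P_n^{\kappa'}(G)}{P_n^\kappa(G)}=-D_n(\kappa')+o_P(1)$$
uniformly on $\Theta$. Changing $o(n)$ edges changes the left side by $o(1)$.

By Theorem 1, $D_n(\kappa^\circ)\to0$, while $\liminf D_n(\kappa')>0$ for each $\kappa'\notin\mathcal E$. By equicontinuity, $D_n$ is eventually bounded below on any compact set disjoint from $\mathcal E$, and is arbitrarily small near $\kappa^\circ$. Integrating against the prior proves part 1.

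Every member of $\mathcal E$ has at least $K^\circ$ blocks, and those with exactly $K^\circ$ blocks are isomorphic to $\kappa^\circ$. Choose $\varepsilon K^\circ$ smaller than the lower bound for $D_n$ on models with fewer than $K^\circ$ blocks. Those models then lose to $\kappa^\circ$ through the likelihood, and models with more blocks lose through the penalty. Among models with $K^\circ$ blocks, the maximizer approaches $\mathcal E$. This proves part 2. ∎
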